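\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\uu}{\underline{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\widetilde{\partial}}
\newcommand{\tu}{\widetilde{u}}

\title{Energy cascade near stable periodic waves of the generalized Korteweg--de Vries equations}
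\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a forward energy cascade takes place near every dispersively spectrally stable periodic wave of a generalized Korteweg--de Vries equation, of any amplitude, unless the nonlinearity is a polynomial of degree at most three on the range of the wave. Some smooth localized perturbations, small in a prescribed Sobolev norm, remain small in the energy norm up to a phase modulation, and yet send a fixed fraction of that norm to arbitrarily high frequencies. As a consequence, higher Sobolev norms grow from arbitrarily small to arbitrarily large values, and bounded orbits are exceptional in the sense of Baire. For polynomials of degree at most three, that is, for the integrable equations of the family, there is no such cascade.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Outline}

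We study how energy moves between scales for solutions of the generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
\p_tu+\p_x(\p_x^2u+f(u))=0\,,\qquad x\in\R\,,
\end{equation}
that start from a localized perturbation of a periodic traveling wave. The function $f$ is smooth. When it is a polynomial of degree at most three, \eqref{gkdv} is the KdV, modified KdV or Gardner equation, which has conserved quantities at every level of regularity. In all other cases the known conservation laws stop at $H^1$.

Whether higher Sobolev norms of Hamiltonian equations do grow in the absence of conservation laws is a question raised by Bourgain \cite{Bo96,Bo00}. For \eqref{gkdv}, the literature we know of consists of upper bounds; see \cite{Sta,OS,PTV}. Growth has been exhibited for other models, mostly on compact domains. We only mention \cite{CKSTT,Chen} for the cubic Schr\"odinger equation on $\T^2$, \cite{Hani,GHHMP} for the same equation near plane waves and finite-gap tori, \cite{GG} for the Szeg\H{o} equation, and \cite{MM,LMMT} for quasilinear equations on the circle. On the line, dispersion works against the sustained interactions that a cascade requires.

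Near periodic waves, the situation is as follows. Spectrally unstable waves are known to be nonlinearly unstable in wide generality \cite{JLL}, so the question concerns stable ones. Rodrigues \cite{Rod} proved that the flow linearized about a cnoidal wave of KdV is bounded in every Sobolev space, up to a modulation of phase. Audiard, Rodrigues and Sun \cite{ARS} removed integrability from this statement. They isolated a condition called dispersive spectral stability, and replaced the explicit formulas of the Lax pair by robust high-frequency expansions of Bloch waves. Recently Bukieda and de Rijk \cite{BdR} proved the nonlinear counterpart for KdV, in $H^2$ and in higher Sobolev spaces, by means of the higher conserved quantities. This leaves open whether high norms are controlled at the nonlinear level when the equation is not integrable.

We show that they are not, and we identify exactly which nonlinearities are responsible. The main tool is the high-frequency description of \cite{ARS}. There it shows that the linearized dynamics does not see the loss of integrability. Here we insert it in the quadratic interactions, where the loss becomes visible.

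\subsection*{Main results}

Fix a nonconstant periodic traveling wave. Passing to its frame and rescaling only replaces $f$ with a positive multiple of $f$ plus an affine function. Thus we assume throughout that the wave is a stationary solution $\uu$, even, of period $2\pi$, with $\uu''+f(\uu)=0$. The linearized operator is
\[
L:=\p_x\cH\,,\qquad \cH:=-\p_x^2-V\,,\qquad V:=f'(\uu)\,.
\]
For $\xi\in\R$ we denote by $L_\xi:=e^{-i\xi x}Le^{i\xi x}$ its Bloch symbol, acting on functions on $\T:=\R/2\pi\Z$. Following \cite{ARS}, the wave is called \emph{dispersively spectrally stable} when three conditions are met.
\begin{itemize}
\item[(D1)] The eigenvalues of all the $L_\xi$ are purely imaginary.
\item[(D2)] Nonzero eigenvalues are algebraically simple, and their second derivative in $\xi$ does not vanish.
\item[(D3)] Zero is an eigenvalue of $L_\xi$ only for $\xi\in\Z$. Its algebraic multiplicity is three, and the three curves through it have distinct first derivatives and nonzero third derivatives.
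\end{itemize}
By a smooth solution on $[0,T]$ we mean a solution in $\uu+C([0,T];H^\infty(\R))$. We write $D:=-i\p_x$.

\begin{thm}[Energy cascade]\label{thm1}
Assume that $\uu$ is dispersively spectrally stable and that $f^{(4)}$ does not vanish identically on the range of $\uu$. There exist positive constants $c_0$, $C_0$ and $(C_s)_{s\geq1}$ with the following property. For any $s\geq1$, $\eps>0$ and $R\geq1$, there are a time $T>0$, a smooth solution $u$ on $[0,T]$ and a phase $\theta\in C([0,T];H^\infty(\R))$ such that, with $w(t):=u(t)-\uu(\,\cdot+\theta(t))$,
\begin{enumerate}
\item $u(0)-\uu\in C_c^\infty(\R)$ and $\|u(0)-\uu\|_{H^s}\leq C_s\,\eps$;
\item $\|w(t)\|_{H^1}+\|\p_x\theta(t)\|_{H^1}\leq C_0\,\eps$ for all $t\in[0,T]$;
\item $\|\one_{|D|\geq R}\,w(T)\|_{H^1}\geq c_0\,\eps$.
\end{enumerate}
\end{thm}

The point is that the constants do not depend on $R$. No smallness or genericity is required of the wave. Moreover the theorem applies to some waves of every equation \eqref{gkdv} with $f^{(4)}\not\equiv0$. Indeed, in the original variables, \cite[Theorem~1.1]{ARS} asserts that small waves near a constant $u_0$, with speed near $c<f'(u_0)$, are dispersively spectrally stable if $f''(u_0)^2>3f'''(u_0)(f'(u_0)-c)$. It suffices to pick $u_0$ with $f''(u_0)f^{(4)}(u_0)\neq0$ and $c$ close to $f'(u_0)$. This covers $f(u)=\pm u^p$ for all integers $p\geq4$.

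The growth does not depend on the choice of phase. To express this we use the space-modulated distance
\[
d_s(u):=\inf_\theta\ \big(\|u-\uu(\,\cdot+\theta)\|_{H^s}+\|\p_x\theta\|_{H^s}\big)\,.
\]

\begin{cor}[Growth of Sobolev norms]\label{cor}
Make the assumptions of Theorem~\ref{thm1}.
\begin{enumerate}
\item For any $s>1$, $\eps>0$ and $\Lambda>0$, there is a smooth solution on some interval $[0,T]$ with
\[
\|u(0)-\uu\|_{H^s}\leq\eps\,,\qquad \sup_{0\leq t\leq T}d_1(u(t))\leq\eps\,,\qquad d_s(u(T))\geq\Lambda\,.
\]
\item For any integer $m\geq2$, the set of $v_0\in H^m(\R)$ such that the solution starting from $\uu+v_0$ exists for all $t\geq0$ and satisfies $\sup_{t\geq0}d_2(u(t))<\infty$ is meagre.
\end{enumerate}
\end{cor}

By contrast, for KdV, \cite{BdR} gives $\sup_{t\geq0}d_2(u(t))\lesssim\|v_0\|_{H^2}$ for all $v_0\in H^3(\R)$ that are small in $H^2(\R)$. Our last statement shows that the cascade is absent from all the integrable equations of the family. It is a variant of an argument of \cite{BLN}, adapted to cnoidal waves in \cite{BdR}.

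\begin{thm}[Integrable cases]\label{thm2}
Assume that $f$ is a polynomial of degree at most three. There exist $\eps_0>0$ and $C$ such that the following holds for $\eps\leq\eps_0$ and any $T$. If a smooth solution satisfies $\|u(0)-\uu\|_{H^2}\leq\eps$ and $u(T)=\uu(\,\cdot+\theta)+w$, with $\theta\in H^\infty(\R)$ and $\|w\|_{H^1}+\|\p_x\theta\|_{H^1}\leq\eps$, then $\|w\|_{H^2}\leq C\eps$.
\end{thm}

Thus, for real-analytic $f$, the cascade occurs near a dispersively spectrally stable wave if and only if $f$ is not a polynomial of degree at most three. We do not estimate the time $T$, and we do not claim that the $H^1$ bound of Theorem~\ref{thm1} persists after it.

The mechanism is the following. A Bloch wave of large wavenumber $\zeta$ travels so fast that it only feels the spatial average of $f'(u)$. A co-periodic eigenmode $\Phi_*$, of frequency $\omega_*$, makes this average oscillate in time, with an amplitude given by the mean of $f''(\uu)\Phi_*$. By completeness of eigenmodes, all these means vanish only when $f''$ is affine on the range of $\uu$. Otherwise, modes close to $\Phi_*$ act as pumps. Each of them raises the frequency of the fast wave by about $\omega_*$, so that the wave climbs a ladder of exact three-wave resonances. A virial identity shows that the climb goes on although the pumps are depleted. The idea of letting low modes drive high ones, and of detecting the transfer through a positive commutator, appears in \cite{MM,LMMT} for a resonant transport operator on the circle. The use of Baire's theorem to produce unbounded orbits comes from \cite{Hani,GG}.

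Section~\ref{s:pre} collects preliminaries. In Section~\ref{s:ladder} we build the ladder and study its dynamics. Theorem~\ref{thm1} is proved in Section~\ref{s:cascade}, and the two other statements in Section~\ref{s:sobolev}. An energy identity is checked in Appendix~\ref{s:identity}.

\section{Preliminaries}\label{s:pre}

\subsection*{Energies and the Cauchy problem}

Let $F$ be the primitive of $f$ for which $\frac12(\uu')^2+F(\uu)=0$, and set
\[
G(u):=u_{xx}+f(u)\,,\qquad e(u):=\tfrac12u_x^2+F(u)\,,\qquad h(u):=\tfrac12u_x^2-F(u)\,.
\]
Then \eqref{gkdv} reads $u_t=-\p_xG(u)$, and we have $\p_xe(u)=u_xG(u)$ and $G(\uu)=e(\uu)=0$. For a smooth function $\alpha$ and $u=\uu+v$ with $v\in H^1(\R)$, define
\[
K_\alpha(u):=\lim_{x_\pm\to\pm\infty}\int_{x_-}^{x_+}\big(\alpha(u)h(u)-\alpha(\uu)h(\uu)\big)\,\dd x\,.
\]
The part of the integrand that is linear in $v$ equals $\p_x(\alpha(\uu)\uu'v)$. Hence the limit exists and is $\cO(\|v\|_{H^1}^2)$ on bounded sets. The gradient of $K_\alpha$ is $-\alpha'(u)e(u)-\alpha(u)G(u)$. Along smooth solutions $K_1$ is constant and, by Appendix~\ref{s:identity},
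\begin{equation}\label{H2}
\frac{\dd}{\dd t}\Big(\|G(u)\|_{L^2}^2+K_{\frac23f'}(u)\Big)=\frac13\int_\R f^{(4)}(u)\,u_x\,e(u)^2\,\dd x\,.
\end{equation}

The classical energy method \cite{Kato} applies to the equation for $v$, since $\uu$ is smooth with bounded derivatives. It gives local well-posedness in $H^m(\R)$ for integers $m\geq2$, with a continuous flow, and solutions keep their regularity as long as they are bounded in $H^2$. For smooth solutions a bound in $H^1$ is enough, because the right-hand side of \eqref{H2} is then $\cO(1+\|v_{xx}\|_{L^2}^{3/2})$.

\begin{lem}\label{l:glue}
Let $\uu+v^1$ and $\uu+v^2$ be smooth solutions on $[0,T]$, and set $v^2_n:=v^2(\cdot,\cdot-2\pi n)$. For large $n\in\mathbb N$, the solution starting from $\uu+v^1(0)+v_n^2(0)$ exists on $[0,T]$. Its difference with $\uu+v^1+v^2_n$ tends to zero in $C([0,T];H^m)$ as $n\to\infty$, for every $m$.
\end{lem}

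\begin{proof}
The sum $v^1+v_n^2$ is bounded in every $H^m$, and $\uu+v^1+v_n^2$ solves \eqref{gkdv} up to
\[
\p_x\big(f(\uu+v^1+v^2_n)-f(\uu+v^1)-f(\uu+v_n^2)+f(\uu)\big)\,.
\]
This tends to zero in every $H^m$, uniformly on $[0,T]$. We conclude with the $H^m$ energy estimate for the difference.
\end{proof}

\subsection*{Bloch waves}

From here to the end of Section~\ref{s:cascade} we make the assumptions of Theorem~\ref{thm1}. A Bloch wave of exponent $\xi$ is a function $\Phi=e^{i\xi x}\phi(x)$ with $\phi$ smooth on $\T$. We write $\langle\phi\rangle$ for the mean over $\T$, and $\langle\Phi,\Psi\rangle:=\langle\overline\Phi\Psi\rangle$ for two Bloch waves with the same exponent. Let
\[
\Sigma:=\{(\xi,\omega)\in\R^2:\ i\omega\text{ is an eigenvalue of }L_\xi\}\,.
\]
This set is invariant under $\xi\mapsto\xi+1$ and under $(\xi,\omega)\mapsto(-\xi,-\omega)$. It is the real zero set of the entire function $\Delta(\xi,\omega):=\det(\mathcal M(\omega)-e^{2\pi i\xi}I)$, where $\mathcal M(\omega)$ is the monodromy matrix of $L\Phi=i\omega\Phi$.

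Let $L\Phi=i\omega\Phi$ with $\omega\neq0$. Then $\cH\Phi$ is an eigenfunction of the adjoint, so by simplicity the real number $\langle\Phi,\cH\Phi\rangle$, the energy of $\Phi$, is not zero. If this energy equals $\omega$, the spectral projection of a Bloch wave $\Psi$ on $\Phi$ has coefficient $\omega^{-1}\langle\cH\Phi,\Psi\rangle$. In particular
\begin{equation}\label{proj}
\text{the coefficient of the projection of }\p_x\Psi\text{ on }\Phi\text{ is }\ i\langle\Phi,\Psi\rangle\,.
\end{equation}
Since $\overline{\Phi(-x)}$ is an eigenfunction for the same $(\xi,\omega)$, simplicity also shows that $|\Phi|^2$ is even.

Let $E_0$ and $E_0^*$ be the generalized kernels of $L_0$ and $L_0^*$. They are three-dimensional and in duality, with $\uu'\in E_0$ and $1,\uu\in E_0^*$. This has two consequences.
\begin{itemize}
\item[(Z1)] The even elements of $E_0^*$ are the combinations of $1$ and $\uu$. Indeed they are orthogonal to $\uu'$, so they form a space of dimension at most two.
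\item[(Z2)] Every smooth odd function on $\T$ can be written $L_0U+\mu\uu'$, with $U$ smooth and $\mu$ constant. Indeed its projection on $E_0$ is orthogonal to $1$ and $\uu$, hence is a multiple of $\uu'$, and $L_0$ is invertible on the spectral complement of $E_0$.
\end{itemize}

\subsection*{Linear bounds}

For $s\in\R$ let $N_s(z)$ be the infimum of $\|w\|_{H^s}+\|\psi_x\|_{H^s}$ over all decompositions $z=w+\psi\uu'$. By \cite[Theorem~1.2]{ARS}, dispersive spectral stability implies $N_s(e^{tL}z)\lesssim_sN_s(z)$ uniformly in $t\in\R$. We use this with $s=-2$. The seminorm
\[
\cN(z):=\sup_{t\in\R}N_{-2}(e^{tL}z)
\]
is then equivalent to $N_{-2}$ and invariant under $e^{tL}$.

Let $\cB$ be the space of real $L^2$ functions with Fourier transform supported in $[-\frac12,\frac12]$. On $\cB$, the $L^2$ norm controls all derivatives in $L^2\cap L^\infty$. Set
\[
\Pi z:=\langle(\uu')^2\rangle^{-1}\,\one_{|D|\leq1/2}(\uu'z)\,.
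\]
This operator is bounded from $H^{-2}$ to $\cB$, and $\Pi(\psi\uu')=\psi$ for $\psi\in\cB$. We claim that
\begin{equation}\label{equiv}
\|w\|_{H^{-2}}+\|\psi_x\|_{L^2}\lesssim\cN(w+\psi\uu')\qquad\text{if }\ w\in H^{-2},\ \Pi w=0,\ \psi\in\cB\,.
\end{equation}
Take any other decomposition $w_1+\psi_1\uu'$. At the cost of $\|\p_x\psi_1\|_{H^{-2}}$, we move the frequencies $|\xi|>\frac12$ of $\psi_1$ into $w_1$. Then $\p_x\psi_1\in\cB$. The very low frequencies of $\psi_1$ are proportional to those of $(\uu')^2\psi_1\in H^{-2}$, so $\psi_1\in\cB$. Now $\psi=\psi_1+\Pi w_1$ and $w=w_1-(\Pi w_1)\uu'$, which gives \eqref{equiv}.

\section{The resonant ladder}\label{s:ladder}

All constants in this section depend only on $f$ and $\uu$.

\subsection*{Large eigenvalue expansions}

We need the first terms of the expansions of \cite[Proposition~4.1]{ARS}, and we derive them in a form that is analytic in the wavenumber. The symbol $\cO_1(\zeta^{-1})$ stands for a quantity that is $\cO(\zeta^{-1})$ and whose derivative in $\zeta$ is $\cO(\zeta^{-2})$.

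\begin{prop}\label{p:hf}
For large $\zeta>0$, $L_\zeta$ has an eigenvalue $i\Omega(\zeta)$, analytic in $\zeta$, with an eigenfunction $\phi_\zeta=1+\cO_1(\zeta^{-1})$ in $H^2(\T)$. Moreover
\[
\Omega(\zeta)=\zeta^3+\cO(\zeta)\,,\qquad\Omega'(\zeta)=3\zeta^2+\cO(1)\,,\qquad\Omega''(\zeta)=6\zeta+\cO(1)\,.
\]
Every $(\xi,\omega)\in\Sigma$ with $\omega$ large satisfies $\omega=\Omega(n+\xi)$ for an integer $n$.
\end{prop}

\begin{proof}
For $\langle\phi\rangle=1$, the equation $\Omega\phi=(D+\zeta)^3\phi-(D+\zeta)(V\phi)$ is equivalent to
\[
\Omega=\zeta^3-\zeta\langle V\phi\rangle\,,\qquad \widehat\phi(n)=\frac{n+\zeta}{(n+\zeta)^3-\Omega}\ \widehat{V\phi}(n)\quad(n\neq0)\,.
\]
Let $|\operatorname{Im}\zeta|\leq1$, with $\operatorname{Re}\zeta$ large, and $\|\phi-1\|_{H^2}\leq1$. We have $|(n+\zeta)^3-\zeta^3|\gtrsim|n|(n^2+|\zeta|^2)$, and the multiplier above is $(3n\zeta)^{-1}+\cO(|\zeta|^{-2})$ uniformly in $n$. The contraction principle yields a solution, analytic in $\zeta$, with
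\[
\phi_\zeta=1+\zeta^{-1}\phi^{(1)}+\cO(|\zeta|^{-2})\,,\qquad\Omega=\zeta^3-\zeta\langle V\rangle+\cO(1)\,,
\]
where $\phi^{(1)}$ is independent of $\zeta$. Cauchy's estimates give the bounds on derivatives. Finally, by \cite[Remark~2.1 and Section~4]{ARS}, the large eigenvalues of $L_\xi$, $|\xi|\leq\frac12$, consist of exactly one eigenvalue $i(n+\xi)^3+\cO(|n|)$ for each large $|n|$. This gives the last claim.
\end{proof}

Dispersive spectral stability allows us to follow this branch down to frequency zero.

\begin{lem}\label{l:branch}
There is $n_0\in\Z$ such that $\Omega$ extends analytically to $(n_0,\infty)$, with graph in $\Sigma$, with $\Omega',\Omega''>0$, and with limit $\Omega(n_0):=0$. The corresponding eigenfunctions have positive energy. If $(\xi,\omega)\in\Sigma$, $0\leq\xi<1$ and $\omega>\Omega(n_0+\xi)$, then $\omega=\Omega(n+\xi)$ for an integer $n>n_0$.
\end{lem}

\begin{proof}
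By (D1) and (D2), $\Sigma\cap\{\omega>0\}$ is a disjoint union of maximal analytic graphs over open intervals. At a finite endpoint, such a graph has no positive cluster value, by maximality, and no infinite one, by Proposition~\ref{p:hf}. Hence it tends to $0$, and the endpoint is an integer by (D3).

Extend $\Omega$ to a maximal graph. Its translate $\Omega(\cdot+1)$ is another one, so $\Omega(\zeta+1)>\Omega(\zeta)$ on the whole domain. If the domain were $\R$, the numbers $i\Omega(-n)$, $n\in\mathbb N$, would be infinitely many eigenvalues of $L_0$ in a bounded set. Thus the domain is a half-line $(n_0,\infty)$. Neither $\Omega''$ nor the energy vanishes there, and both are positive for large $\zeta$. Since $\Omega$ is positive, strictly convex and tends to $0$ at $n_0$, we get $\Omega'>0$.

For the last claim, the maximal graph through $(\xi,\omega)$ stays above $\Omega(n_0+\cdot)$ to the right of $\xi$. It is therefore defined on $[\xi,\infty)$ and unbounded, so it is a translate of $\Omega$.
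\end{proof}

For $\zeta>n_0$, let $\Phi_\zeta$ be an eigenfunction of exponent $\zeta$, frequency $\Omega(\zeta)$ and energy $\Omega(\zeta)$, locally smooth in $\zeta$. The energy of $e^{i\zeta x}\phi_\zeta$ is $\zeta^2(1+\cO_1(\zeta^{-1}))$. Hence for large $\zeta$ we may take
\begin{equation}\label{Phi}
\Phi_\zeta=\zeta^{1/2}\,e^{i\zeta x}\,\big(1+\cO_1(\zeta^{-1})\big)\,,
\end{equation}
with the remainder measured in $H^2(\T)$.

\subsection*{Choice of the pump}

The next lemma is the only place where the assumption on $f^{(4)}$ is used.

\begin{lem}\label{l:pump}
There is an integer $n_*>n_0$ such that $\langle f''(\uu)\,\Phi_{n_*}\rangle\neq0$.
\end{lem}

\begin{proof}
The operator $-iL_0=D^3-DV$ is a relatively compact perturbation of the self-adjoint operator $D^3+\frac12$, whose inverse is of trace class. By Keldysh's theorem \cite[Chapter~V, Theorem~10.1]{GK}, its generalized eigenfunctions span a dense subspace of $L^2(\T)$. By Lemma~\ref{l:branch} with $\xi=0$, those with a nonzero eigenvalue are the $\Phi_n$, $n>n_0$, and their conjugates. If the real function $f''(\uu)$ were orthogonal to all of them, it would belong to $E_0^*$. Being even, it would be an affine function of $\uu$, by (Z1). Then $f^{(4)}$ would vanish on the range of $\uu$.
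\end{proof}

\subsection*{Resonances}

Fix $\kappa_*\in(0,\frac14)$ such that $\Omega(n_*+\kappa_*)-\Omega(n_*)<\Omega(n_0+1)$. For large $\zeta$ consider the equation
\begin{equation}\label{step}
\Omega(\zeta+\kappa)-\Omega(\zeta)-\Omega(n_*+\kappa)=0\,.
\end{equation}
By convexity its left-hand side increases with $\kappa\geq0$. It is negative at $0$ and positive at $\kappa_*$. So \eqref{step} has a unique positive root $\kappa(\zeta)<\kappa_*$, analytic in $\zeta$, and
\[
\kappa(\zeta)\asymp\zeta^{-2}\,,\qquad
-\kappa'(\zeta)=\frac{\Omega'(\zeta+\kappa)-\Omega'(\zeta)}{\Omega'(\zeta+\kappa)-\Omega'(n_*+\kappa)}\asymp\zeta^{-3}\,.
\]
Define the coupling
\[
g(\zeta):=\big|\big\langle f''(\uu)\,\Phi_\zeta\,\Phi_{n_*+\kappa(\zeta)}\,\overline{\Phi_{\zeta+\kappa(\zeta)}}\big\rangle\big|\,.
\]
By \eqref{Phi} and Lemma~\ref{l:pump}, $g(\zeta)^2=\gamma\,\zeta^2(1+\cO_1(\zeta^{-1}))$ with $\gamma:=|\langle f''(\uu)\Phi_{n_*}\rangle|^2>0$. We fix $\zeta_*$ so large that all the above holds on $[\zeta_*-1,\infty)$, together with $g(\zeta)\asymp\zeta$ and $(g^2)'(\zeta)\asymp\zeta$.

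Given $\zeta_0\geq\zeta_*$, set $\kappa_k:=\kappa(\zeta_k)$ and $\zeta_{k+1}:=\zeta_k+\kappa_k$ for $k\geq0$. The \emph{rungs} and the \emph{pumps} are the points of $\Sigma$ given by
\[
\fa_k:=(\zeta_k,\Omega(\zeta_k))\,,\qquad\fb_k:=(\kappa_k,\Omega(n_*+\kappa_k))\,.
\]
Equation \eqref{step} says that $\fa_k+\fb_k=\fa_{k+1}$. For a suitable $\zeta_0$ there is no other quadratic resonance.

\begin{lem}\label{l:nonres}
One can choose $\zeta_0\in[\zeta_*,\zeta_*+1]$ so that the following holds.
\begin{enumerate}
\item The exponents of the points $\pm\fa_k$, $\pm\fb_k$ are pairwise distinct modulo $1$.
\item Up to a sign, the only nonzero sums of two of these points that lie in $\Sigma$ are $\fa_k+\fb_k$, $\fa_{k+1}-\fb_k$ and $\fa_{k+1}-\fa_k$.
\end{enumerate}
\end{lem}

\begin{proof}
All the points depend analytically on $\zeta_0\in[\zeta_*,\infty)$, and $\kappa_k$ decreases strictly with $k$. For fixed $k$, we have $\zeta_k-\zeta_0\to0$ and $\kappa_k\to0$ as $\zeta_0\to\infty$. So the difference of two of the exponents in (1) is either unbounded, or nonzero and tending to zero. Being a nonconstant analytic function, it is an integer for only countably many $\zeta_0$.

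Let now $(\xi,\omega)$ be a nonzero sum that is not listed in (2). Since $\Delta(\xi,\omega)$ is analytic in $\zeta_0$, it suffices to show that $(\xi,\omega)$ cannot lie in $\Sigma$ for all large $\zeta_0$. Suppose that it does.

If the sum is $\fb_k-\fb_l$ with $k<l$, then $0<\xi<1$. Strict convexity and the choice of $\kappa_*$ give $\Omega(n_0+\xi)<\omega<\Omega(n_0+1)$. This contradicts Lemma~\ref{l:branch}.

In the remaining cases, up to a sign, either $\omega\to\infty$, or $\xi\to0^+$ and $\omega$ has a positive limit. By Proposition~\ref{p:hf} and Lemma~\ref{l:branch}, $\omega=\Omega(n+\xi)$ for large $\zeta_0$. The integer $n=\Omega^{-1}(\omega)-\xi$ is continuous in $\zeta_0$, hence constant.
\begin{itemize}
\item For $\fa_k+\fa_l$ we have $\omega\sim2\zeta_0^3$ and $\Omega(n+\xi)\sim8\zeta_0^3$, which is absurd.
\item For $\fa_k\pm\fb_l$, the bound $\omega-\Omega(\zeta_k)=\cO(1)$ forces $n=0$. With the sign $+$, uniqueness in \eqref{step} gives $\kappa_l=\kappa(\zeta_k)$, so $k=l$. With the sign $-$, it gives $\kappa_l=\kappa(\zeta_k-\kappa_l)$, so $\zeta_k-\kappa_l=\zeta_l$ and $k=l+1$. Both sums are listed in (2).
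\item The sums $\fb_k+\fb_l$, and $\fa_k-\fa_l=\fb_l+\dots+\fb_{k-1}$ with $k\geq l+2$, are sums of $j\geq2$ pumps. Thus $\omega=j\Omega(n_*)+\Omega'(n_*)\xi+o(\xi)$. It follows that $\Omega(n)=j\Omega(n_*)$ and $\Omega'(n)=\Omega'(n_*)$, which contradicts strict convexity.
\end{itemize}
Altogether only countably many values of $\zeta_0$ are excluded.
\end{proof}

We fix such a $\zeta_0$, and set $g_k:=g(\zeta_k)$ and $g_{-1}:=0$. Since $\Omega(\zeta_k)-\Omega(\zeta_0)\asymp k$,
\begin{equation}\label{gk}
\zeta_k\asymp g_k\asymp(1+k)^{1/3}\,,\qquad g_k^2-g_{k-1}^2\gtrsim(1+k)^{-1/3}\qquad(k\geq0)\,.
\end{equation}
We attach to $\fa_k$ the eigenfunction $\Phi_{\fa_k}:=\Phi_{\zeta_k}$. To $\fb_k$ we attach the unimodular multiple $\Phi_{\fb_k}$ of $\Phi_{n_*+\kappa_k}$ for which
\begin{equation}\label{phase}
\big\langle f''(\uu)\,\Phi_{\fa_k}\Phi_{\fb_k}\overline{\Phi_{\fa_{k+1}}}\big\rangle=ig_k\,.
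\end{equation}

\subsection*{Transport along the ladder}

Keep the rungs $\fa_0,\dots,\fa_M$ and the pumps $\fb_0,\dots,\fb_{M-1}$. As we shall see, their amplitudes obey
\begin{equation}\label{chain}
\dot a_k=g_{k-1}b_{k-1}a_{k-1}-g_k\overline{b_k}\,a_{k+1}\,,\qquad\dot b_k=-g_k\overline{a_k}\,a_{k+1}\,,
\end{equation}
where terms involving an absent mode are dropped. We take the data
\begin{equation}\label{data}
a_0(0)=1\,,\qquad a_k(0)=0\quad(k\geq1)\,,\qquad b_k(0)=\sqrt2\,.
\end{equation}

\begin{prop}\label{p:transport}
The solution of \eqref{chain}--\eqref{data} is real and global, with $\sum_ka_k^2=1$ and $1\leq b_k^2\leq2$. There is $c_1>0$ such that, for every large $M$ and some $\tau_M>0$,
\[
\sum_{k\geq c_1M}k\,a_k(\tau_M)^2\geq c_1M\,.
\]
\end{prop}

\begin{proof}
In this proof we redefine $g_M:=0$. Let $\rho_k:=\sum_{j>k}a_j^2$ and $G_k:=g_kb_k$, with $G_{-1}=G_M=0$. The sum $\sum a_k^2$ is conserved, and $\dot\rho_k=2G_ka_ka_{k+1}=-\frac{\dd}{\dd\tau}b_k^2$. Hence $b_k^2=2-\rho_k$, which proves the first assertion.

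Let $S:=\sum_kka_k^2=\sum_k\rho_k$. Then $\dot S=2\sum_kG_ka_ka_{k+1}$ and $\dot G_k=-g_k^2a_ka_{k+1}$. When we differentiate again, the products $a_{k-1}a_{k+1}$ cancel, and
\[
\tfrac12\ddot S=\sum_{k=0}^M(G_k^2-G_{k-1}^2)\,a_k^2-\sum_{k=0}^{M-1}g_k^2\,a_k^2\,a_{k+1}^2\,.
\]
Now $G_k^2-G_{k-1}^2=(g_k^2-g_{k-1}^2)(2-\rho_k)+g_{k-1}^2a_k^2$, and the last sum is at most $\frac12\sum_k(g_k^2+g_{k-1}^2)a_k^4$. Therefore
\[
\tfrac12\ddot S\geq\sum_{k=0}^M(g_k^2-g_{k-1}^2)\big(2-\rho_k-\tfrac12a_k^2\big)\,a_k^2\,.
\]
The middle factor lies in $[1,2]$. By \eqref{gk} we obtain
\begin{equation}\label{virial}
\ddot S\geq c\,M^{-1/3}(1-a_M^2)-C\,M^{2/3}a_M^2\,.
\end{equation}

It remains to control the top rung. Let $Y:=\sum_k\exp(k^{2/3})\,a_k^2$. The increments of $k^{2/3}$ are $\cO((1+k)^{-1/3})$ and $|G_k|\lesssim(1+k)^{1/3}$, so
\[
\dot Y=2\sum_k\big(\exp((k+1)^{2/3})-\exp(k^{2/3})\big)\,G_ka_ka_{k+1}\leq C'\,Y\,.
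\]
As $Y(0)=1$, we get $a_M^2\leq\exp(-\frac12M^{2/3})$ up to the time $\tau_M:=M^{2/3}/(2C')$. For large $M$, \eqref{virial} then gives $\ddot S\geq\frac c2M^{-1/3}$ on $[0,\tau_M]$. Since $S(0)=\dot S(0)=0$, it follows that $S(\tau_M)\geq2c_1M$ for some $c_1>0$. The indices $k<c_1M$ contribute at most $c_1M$ to $S$.
\end{proof}

\section{Energy cascade -- proof of Theorem~\ref{thm1}}\label{s:cascade}

\subsection*{Stability of approximate solutions}

We must follow a perturbation of size $\delta$ over times of order $\delta^{-1}$. Two difficulties arise: the linearized flow is only bounded up to a phase, and the nonlinearity loses derivatives. We use modulated coordinates as in \cite{JNRZ}. We estimate a weak norm with the linear bound of \cite{ARS}, and we recover the derivatives from the conservation of $K_1$.

\begin{prop}\label{p:stab}
Let $C_1,\tau_*>0$. There are $C,\delta_0>0$ such that the following holds for $0<\delta\leq\delta_0$. Let $W=\uu+p$, with $p\in C^1([0,\tau_*/\delta];H^\infty)$, and assume that $r:=W_t+\p_xG(W)$ splits as $r=\mu\uu'+r_0$, where at all times
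\[
\|p\|_{W^{4,\infty}}\leq C_1\delta\,,\qquad\|\mu\|_{L^2}\leq C_1\delta^{3/2}\,,\qquad\|\mu_x\|_{H^1}+\|r_0\|_{H^1}\leq C_1\delta^{5/2}\,.
\]
Then the solution $u$ with $u(0)=W(0)$ is smooth on $[0,\tau_*/\delta]$. Moreover there is $\psi\in C^1([0,\tau_*/\delta];\cB)$, with $\psi(0)=0$, such that $w(t,y):=u(t,y-\psi(t,y))-W(t,y)$ satisfies
\[
\|w\|_{H^1}+\|\psi_y\|_{L^2}+\|\psi_t\|_{L^2}\leq C\,\delta^{3/2}\,.
\]
\end{prop}

\begin{proof}
Let $\fn:=\|w\|_{H^1}+\|\psi_y\|_{L^2}$. We argue on a time interval on which $\fn\leq\delta$. Brackets denote here the scalar product of $L^2(\R)$, and $\cG:=G(W)$, so that $\|\cG\|_{W^{2,\infty}}\lesssim\delta$.

\emph{Step 1: the modulated equation.} With $\tp:=(1-\psi_y)^{-1}\p_y$, the function $\tu:=W+w$ solves
\[
\tu_t+\psi_t\,\tp\tu+\tp^3\tu+\tp f(\tu)=0\,.
\]
We impose $\Pi w=0$, that is,
\[
\Pi(\psi_t\,\tp\tu)=-\Pi\big(\tp^3\tu+\tp f(\tu)+W_t\big)\,.
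\]
Since $\tp\tu-\uu'$ is $\cO(\delta)$ in $L^2+L^\infty$, the left-hand side is an invertible linear function of $\psi_t\in\cB$. As $u$ is smooth, this is a locally Lipschitz differential equation for $\psi$ in $\cB$. We define $\psi$ as its solution with $\psi(0)=0$.

Expanding the equation in $(w,\psi_y,\psi_t)$ gives
\begin{equation}\label{weq}
w_t+\psi_tW_y+\p_y\ell+\psi_y\cG_y=-r+Q\,,\qquad\ell:=w_{yy}+f'(W)w+2\psi_yW_{yy}+\psi_{yy}W_y\,.
\end{equation}
The remainder $Q$ contains three kinds of terms. The first are products of $\p_y^jw$, $j\leq3$, with a coefficient that vanishes with $(\psi_y,\psi_t)$. The second are at least quadratic in $\psi_y$, $\psi_t$ and their derivatives. The last is $\p_y$ of a term $\cO(w^2)$. All $y$-derivatives of $\psi_y$ and $\psi_t$ are controlled by their $L^2$ norms, so
\begin{equation}\label{Q}
Q=Q_0+\p_yQ_1+\p_y^2Q_2\,,\qquad\|Q_j\|_{L^1\cap L^2}\lesssim\fn\,(\fn+\|\psi_t\|_{L^2})\,.
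\end{equation}

\emph{Step 2: the weak norm.} Let $z:=w+\psi\uu'$. We have $Lz=-\p_y(w_{yy}+Vw+2\psi_y\uu''+\psi_{yy}\uu')$, hence $\|Lz\|_{H^{-2}}\lesssim\fn$. Replacing $W$ with $\uu$ in the left-hand side of \eqref{weq}, we obtain
\[
z_t-Lz=-\mu\uu'+\mathcal F\,,\qquad\|\mathcal F\|_{H^{-2}}\lesssim\delta^{5/2}+\delta\,(\fn+\|\psi_t\|_{L^2})\,.
\]
We apply $\Pi$, use $\Pi z=\psi$, and absorb the term $\delta\|\psi_t\|_{L^2}$. This yields
\begin{equation}\label{psit}
\|\psi_t\|_{L^2}\lesssim\fn+\delta^{3/2}\,.
\end{equation}
Note that $\cN(\mu\uu')\lesssim\|\mu_y\|_{L^2}$ and $z(0)=0$. Duhamel's formula and \eqref{equiv} therefore give
\begin{equation}\label{weak}
\|w(t)\|_{H^{-2}}+\|\psi_y(t)\|_{L^2}\lesssim I(t):=\int_0^t\big(\delta\,\fn(t')+\delta^{5/2}\big)\,\dd t'\,.
\end{equation}

\emph{Step 3: the energy.} Let $Z:=w+\psi W_y$ and
\[
E:=K_1(u)-K_1(W)+\langle\cG,Z\rangle\,.
\]
In the variable $y$, the density $h(u)\,\dd x$ becomes
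\[
\Big(\frac{(W_y+w_y)^2}{2(1-\psi_y)}-(1-\psi_y)F(W+w)\Big)\,\dd y\,.
\]
Its linear part in $(w,w_y,\psi_y)$ is $W_yw_y-f(W)w+\psi_y\,e(W)$, whose integral is $-\langle\cG,Z\rangle$. Thus $E$ is the integral of the quadratic Taylor remainder, and
\begin{equation}\label{coer}
E(0)=0\,,\qquad E\geq\tfrac14\|w_y\|_{L^2}^2-C\big(\|w\|_{L^2}^2+\|\psi_y\|_{L^2}^2\big)\,.
\end{equation}

To differentiate $E$, set $\mathcal A:=\p_y^2+f'(W)$. Then $\mathcal AW_y=\cG_y$ and $\mathcal AZ=\ell+\psi\cG_y$. From \eqref{weq} and $W_t=r-\cG_y$ we get
\[
Z_t=-\p_y\mathcal AZ-r+\psi r_y+Q\,,\qquad\cG_t=\mathcal A(r-\cG_y)\,,\qquad\frac{\dd}{\dd t}K_1(W)=-\langle\cG,r\rangle\,.
\]
Since $K_1(u)$ is constant and $\mathcal A$ is symmetric,
\[
\frac{\dd E}{\dd t}=\langle r,\mathcal AZ\rangle+\langle\cG,\psi r_y+Q\rangle=\langle r,\ell\rangle-\langle\psi_y\cG,r\rangle+\langle\cG,Q\rangle\,.
\]
By \eqref{Q} and \eqref{psit}, the last two terms are $\cO(\fn(\delta\fn+\delta^{5/2}))$. In the first one, write $r=\mu W_y+r_1$, with $\|r_1\|_{H^1}\lesssim\delta^{5/2}$. We have $\|\ell\|_{H^{-1}}\lesssim\fn$, and
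\[
\langle\mu W_y,\ell\rangle=\langle\mu\cG_y+2\mu_yW_{yy}+\mu_{yy}W_y,\,w\rangle-\langle\mu_y,\psi_yW_y^2\rangle=\cO(\delta^{5/2}\fn)\,.
\]
Hence $|\dd E/\dd t|\lesssim\fn\,(\delta\fn+\delta^{5/2})$.

\emph{Step 4: conclusion.} Let $\fn_*(t):=\sup_{[0,t]}\fn$. We combine the last bound with \eqref{weak} and \eqref{coer}, and interpolate $L^2$ between $H^{-2}$ and $H^1$. This gives $\fn_*^2\lesssim\fn_*I+I^2$, so $\fn_*\lesssim I$. By Gronwall's lemma, $\fn\lesssim\delta^{3/2}$ for $t\leq\tau_*/\delta$, which improves on $\fn\leq\delta$ when $\delta$ is small. By \eqref{psit}, $\psi$ stays bounded in $\cB$, hence $u-\uu$ stays bounded in $H^1$. So both $u$ and $\psi$ extend to the whole interval.
\end{proof}

\subsection*{Approximate solutions}

The construction follows the usual lines of resonant geometric optics \cite{JMR}. Fix a large $M$. Let $j$ range over the modes $\fa_0,\dots,\fa_M,\fb_0,\dots,\fb_{M-1}$. We denote by $(\xi_j,\omega_j)$ their coordinates, by $A_j$ their amplitudes $a_k$ or $b_k$, and by $v_j$ the corresponding slope $\Omega'(\zeta_k)$ or $\Omega'(n_*+\kappa_k)$.

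Choose $\chi\in C_c^\infty((-1,2))$, with $0\leq\chi\leq1$ and $\chi=1$ on $[0,1]$. For $\nu\geq0$, let $A_j(\tau,X)$ solve the semilinear hyperbolic system obtained from \eqref{chain} by replacing $\dot A_j$ with $(\p_\tau-\nu v_j\p_X)A_j$, with data \eqref{data} multiplied by $\chi(X)$. For $\nu=0$ the solution is $\chi(X)A^0(\chi(X)\tau)$, where $A^0$ is the solution of Proposition~\ref{p:transport}. By continuous dependence on $\nu$, for small $\nu>0$ the solution exists on $[0,\tau_M]$ and is close to this one in $C([0,\tau_M];L^2)$. It is smooth and compactly supported. We fix $\nu=\nu(M)>0$ such that
\begin{equation}\label{env}
\sup_{[0,\tau_M]}\sum_k\big((1+k)\|a_k\|_{L^2}^2+\|b_k\|_{L^2}^2\big)\leq20M\,,\qquad\sum_{k\geq c_1M}k\,\|a_k(\tau_M)\|_{L^2}^2\geq\frac{c_1M}2\,.
\end{equation}
Set
\[
U_1(t,x):=\sum_jA_j(\delta t,\nu\delta x)\,e^{i\omega_jt}\,\Phi_j(x)+\text{c.c.}
\]
When $\uu+\delta U_1$ is inserted in \eqref{gkdv}, the terms of order $\delta$ vanish. Those of order $\delta^2$ are
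\[
\sum_je^{i\omega_jt}\Big(\p_\tau A_j\,\Phi_j+\nu\,\p_XA_j\,(3\Phi_j''+V\Phi_j)\Big)+\text{c.c.}+\tfrac12\p_x\big(f''(\uu)U_1^2\big)\,,
\]
where the last derivative does not act on the amplitudes. This is a finite sum of terms $B(\delta t,\nu\delta x)e^{i\omega t}\Psi(x)$, with $\Psi$ a Bloch wave of exponent $\xi$. By Lemma~\ref{l:nonres} they are of three types.
\begin{itemize}
\item If $(\xi,\omega)\notin\Sigma$, then $i\omega-L_\xi$ is invertible, and a corrector of the same form cancels the term.
\item If $(\xi,\omega)=\pm(\xi_j,\omega_j)$, a corrector cancels everything except the spectral projection on the mode. Differentiating the eigenvalue equation in $\xi$ shows that the projection of $3\Phi_j''+V\Phi_j$ on $\Phi_j$ has coefficient $-v_j$. By \eqref{proj} and \eqref{phase}, the product $f''(\uu)\Phi_{\fa_k}\Phi_{\fb_k}$ contributes $-g_ka_kb_k$ to the mode $\fa_{k+1}$. Likewise the modes $\fa_k$ and $\fb_k$ receive $g_k\overline{b_k}a_{k+1}$ and $g_k\overline{a_k}a_{k+1}$. So the sum of the projections vanishes, by the equations for the $A_j$.
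\item If $(\xi,\omega)=(0,0)$, the term is $|A_j|^2\,\p_x(f''(\uu)|\Phi_j|^2)$. Its periodic factor is odd. By (Z2), a corrector cancels it up to a multiple of $|A_j|^2\uu'$.
\end{itemize}
Let $U_2$ be the sum of the correctors, which is real, and let $W:=\uu+\delta U_1+\delta^2U_2$. Its residual is
\[
\delta^2\mu^\flat(\delta t,\nu\delta x)\,\uu'+r_0\,,
\]
where $\mu^\flat$ is smooth and compactly supported. The term $r_0$ is $\cO(\delta^3)$ with all its derivatives, and is supported in an interval of length $\cO(\delta^{-1})$. Thus Proposition~\ref{p:stab} applies on $[0,T]$, $T:=\tau_M/\delta$, with a constant $C_1$ that depends on $M$ but not on $\delta$.

\subsection*{Proof of Theorem~\ref{thm1}}

Given $R$, use \eqref{gk} to fix a large $M$ such that $\zeta_k>R$ for all $k\geq c_1M$. Let $u$ and $\psi$ be given by Proposition~\ref{p:stab}, and let $x\mapsto x+\theta(t,x)$ be the inverse of $y\mapsto y-\psi(t,y)$. Integration in time gives $\|\psi\|_{L^2}=\cO_M(\delta^{1/2})$. Hence
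\[
\|\theta\|_{L^\infty}=\|\psi\|_{L^\infty}\lesssim\|\psi\|_{L^2}^{1/2}\|\psi_y\|_{L^2}^{1/2}=\cO_M(\delta)\,,\qquad\|\theta_x\|_{H^1}=\cO_M(\delta^{3/2})\,.
\]
Since $\|W-\uu\|_{H^2}=\cO_M(\delta^{1/2})$, composing $W-\uu$ with $x+\theta$ changes it by $\cO_M(\delta^{3/2})$ in $H^1$. From now on $w$ has the meaning given in Theorem~\ref{thm1}, and we have shown that
\[
w=u-\uu(\,\cdot+\theta)=\delta U_1+\cO_M(\delta^{3/2})\qquad\text{in }C([0,T];H^1)\,.
\]

Write $\Phi_j=\sum_n\widehat\Phi_{j,n}\,e^{i(\xi_j+n)x}$. The Fourier transform of $U_1$ concentrates, at scale $\nu\delta$, near the points $\pm(\xi_j+n)$. These are pairwise distinct by Lemma~\ref{l:nonres}. So, uniformly in time, as $\delta\to0$,
\[
\frac\nu\delta\,\|\delta U_1(t)\|_{H^s}^2=2\sum_j\|A_j(\delta t)\|_{L^2}^2\sum_n\big(1+(\xi_j+n)^2\big)^s\,|\widehat\Phi_{j,n}|^2+o(1)\,.
\]
For the pumps and for $\fa_0$, the inner sum is bounded by a constant depending only on $s$. These are the only modes present at $t=0$. For $\fa_k$ and $s=1$, the inner sum is $\cO(\zeta_k^3)=\cO(1+k)$ by \eqref{Phi}. The single term $n=0$, located at the frequency $\zeta_k$, is already $\gtrsim\zeta_k^3\gtrsim k$. Set $\eta:=(M\delta/\nu)^{1/2}$. By \eqref{env}, for all small $\delta$,
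\begin{equation}\label{one}
\|u(0)-\uu\|_{H^s}\leq C_s'\eta\,,\qquad\sup_{[0,T]}\big(\|w\|_{H^1}+\|\theta_x\|_{H^1}\big)\leq C_0'\eta\,,\qquad\|\one_{|D|\geq R}w(T)\|_{H^1}\geq c_0'\eta\,,
\end{equation}
with positive constants that are independent of $M$, $\nu$ and $\delta$.

This is the theorem with $\eps$ replaced by $\eta$, which is small in a way that depends on $R$. To reach the prescribed $\eps$, fix $\delta$ so small that $\eta\leq\eps$, and let $N:=\lceil\eps^2/\eta^2\rceil$. Using Lemma~\ref{l:glue} $N-1$ times, we superpose $N$ copies of $u-\uu$, translated by multiples of $2\pi$ that are very far from each other. As a phase we take the sum of the translates of $\theta$. As the separations tend to infinity, the new $w$ differs from the sum of the translates of the old one by $o(1)$ in $C([0,T];H^1)$. These translates are asymptotically orthogonal, uniformly on $[0,T]$. So each norm in \eqref{one} is multiplied by $\sqrt N$, up to $o(1)$. Since $\eps\leq\sqrt N\eta\leq\sqrt2\,\eps$, the proof of Theorem~\ref{thm1} is complete.\qed

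\section{Sobolev norms -- proofs of Corollary~\ref{cor} and Theorem~\ref{thm2}}\label{s:sobolev}

Both proofs rely on the fact that $G$ does not involve the phase. If $u=\uu^\theta+w$, where $\uu^\theta:=\uu(\,\cdot+\theta)$, then
\[
G(u)-w_{xx}=(2\theta_x+\theta_x^2)\,\uu''(\,\cdot+\theta)+\theta_{xx}\,\uu'(\,\cdot+\theta)+f(\uu^\theta+w)-f(\uu^\theta)\,.
\]
Therefore, with $C(\cdot)$ nondecreasing,
\begin{equation}\label{Gw}
\|w\|_{H^1}+\|\theta_x\|_{H^1}\leq\Lambda\quad\Longrightarrow\quad\|G(u)-w_{xx}\|_{L^2}\leq C(\Lambda)\,\Lambda\,.
\end{equation}

\subsection*{Proof of Corollary~\ref{cor}}

Apply Theorem~\ref{thm1} with $\eps':=\eps/\max(C_0,C_s)$, and suppose that $d_s(u(T))<\Lambda$. Then $u(T)$ has a second decomposition, whose remainder $\widetilde w$ satisfies $\|\widetilde w\|_{H^s}\leq\Lambda$. By \eqref{Gw}, $\|(w(T)-\widetilde w)_{xx}\|_{L^2}$ is bounded independently of $R$. Hence
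\[
c_0\eps'\leq\|\one_{|D|\geq R}w(T)\|_{H^1}\leq R^{1-s}\Lambda+C(\Lambda,\eps)\,R^{-1}\,.
\]
This is false for large $R$, which proves the first point.

For the second point, let $\mathcal S_\Lambda$ be the set of $v_0\in H^m$ whose solution exists for all $t\geq0$ and satisfies $\|u(t)\|_{L^\infty}+\|G(u(t))\|_{L^2}\leq\Lambda$ at all times. By \eqref{Gw}, the set in the statement is contained in the union of the $\mathcal S_\Lambda$, $\Lambda\in\mathbb N$.

Each $\mathcal S_\Lambda$ is closed. Indeed, by continuity of the flow, the solution issued from a limit point obeys the same bound on its interval of existence. For $v=u-\uu$, the equation $v_t=-\p_xG(u)$ then bounds $v$ in $H^{-1}$ on bounded time intervals. The identity $v_{xx}=G(u)-(f(u)-f(\uu))$ and interpolation bound it in $H^2$. So the solution is global.

Suppose that $\mathcal S_\Lambda$ contains a ball, whose center $v^1(0)$ we may take in $H^\infty$. By Theorem~\ref{thm1} with $R$ large and \eqref{Gw}, there is a smooth solution $\uu+v^2$ with $\|v^2(0)\|_{H^m}$ smaller than the radius and $\|G(\uu+v^2(T))\|_{L^2}>\Lambda$. For the solution $u_n$ of Lemma~\ref{l:glue},
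\[
\lim_{n\to\infty}\|G(u_n(T))\|_{L^2}^2=\|G(\uu+v^1(T))\|_{L^2}^2+\|G(\uu+v^2(T))\|_{L^2}^2>\Lambda^2\,.
\]
This is a contradiction, so $\mathcal S_\Lambda$ has empty interior.\qed

\subsection*{Proof of Theorem~\ref{thm2}}

Let $\alpha:=\frac23f'$. By \eqref{H2}, the quantity $\|G(u)\|_{L^2}^2+K_\alpha(u)$ is conserved, and it is $\cO(\eps^2)$ initially. We change variables through $y=x+\theta(x)$, write $J:=1+\theta_x$, and use $F(\uu)=-\frac12(\uu')^2$. This gives
\[
K_\alpha(\uu^\theta)=\frac12\int_\R\alpha(\uu)\,(\uu')^2\,\big(J+J^{-1}-2\big)\,\dd y=\cO(\eps^2)\,.
\]
On the segment from $\uu^\theta$ to $u(T)$, the gradient $-\alpha'e-\alpha G$ of $K_\alpha$ is $\cO(\eps)$ in $H^{-1}$. Hence $K_\alpha(u(T))=\cO(\eps^2)$. It follows that $\|G(u(T))\|_{L^2}\lesssim\eps$, and \eqref{Gw} gives $\|w_{xx}\|_{L^2}\lesssim\eps$.\qed

\appendix

\section{The higher-order energy identity}\label{s:identity}

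We check \eqref{H2}. Write $G$ and $e$ for $G(u)$ and $e(u)$, which belong to $H^\infty(\R)$ for a smooth solution. Since $G_t=-(\p_x^2+f'(u))G_x$,
\[
\frac{\dd}{\dd t}\|G\|_{L^2}^2=\int f''(u)\,u_x\,G^2\,\dd x\,.
\]
Next, using $u_t=-G_x$ and $u_xG=e_x$,
\begin{align*}
\frac{\dd}{\dd t}K_\alpha(u)&=\int\big(\alpha'(u)\,e+\alpha(u)\,G\big)\,G_x\,\dd x
=-\int\alpha''(u)\,e\,e_x\,\dd x-\frac32\int\alpha'(u)\,u_x\,G^2\,\dd x\\
&=\frac12\int\alpha'''(u)\,u_x\,e^2\,\dd x-\frac32\int\alpha'(u)\,u_x\,G^2\,\dd x\,.
\end{align*}
For $\alpha=1$ this is the conservation of $K_1$. For $\alpha=\frac23f'$, the sum of the two identities is \eqref{H2}.

\end{document}
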